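\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lla}{\langle\!\langle}
\newcommand{\rra}{\rangle\!\rangle}
\newcommand{\hj}{\hat\jmath}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Cov}{Cov}

\title{Derivation of the Compressible Navier--Stokes Equations from Lattice Gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the compressible Navier--Stokes equations from stochastic lattice gases in dimension $d\ge3$. The jump rates do not depend on the size $n$ of the system, and the number of conservation laws is arbitrary. Apart from finite range, we only assume irreducibility and the invariance of a product measure. While the flow is smooth, the conserved fields follow the Navier--Stokes equations, with Green--Kubo transport coefficients, up to an error $o(1/n)$. This holds for every Mach number between $1/n$ and $1$. The proof combines a relative entropy estimate with a Liouville theorem for the generator.
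\end{abstract}

\maketitle

\section{Introduction}

A fluid observed at a space-time scale $n$ is described to leading order by the Euler equations. Viscosity and heat conduction enter at order $1/n$, and the result is the compressible Navier--Stokes system. This system is not scale invariant, so it cannot be obtained as a scaling limit. To derive it from a microscopic dynamics, one has to identify the error in the law of large numbers that leads to the Euler equations. See \cite{Spo} and Chapter 7 of \cite{KL} for discussions of this problem.

The Euler equations were derived, in the smooth regime and in the presence of conservative noise, by the relative entropy method \cite{Yau,OVY}. Beyond this order there are two main lines of results. The first concerns the \emph{incompressible} limit, in which the flow has amplitude $1/n$ and is observed at times $n^2$. Esposito, Marra and Yau \cite{EMY} derived the incompressible Navier--Stokes equations from exclusion processes with collisions. Temperature was included in \cite{BEM}, weak solutions in \cite{QY}, and models with $n$-dependent rates are treated in \cite{BL,MTX}. The second line concerns flows of amplitude one. Landim, Olla and Yau \cite{LOY} identified the viscous correction to the Burgers equation for the asymmetric simple exclusion process in $d\ge3$, which has a single conservation law. A correction of this type is also known for hard rods \cite{BS}, which are integrable. To our knowledge, the compressible equations have not been derived for any non-integrable system with several conservation laws.

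Jara and Menezes \cite{JM} showed that a quantitative form of the relative entropy method resolves the error in a hydrodynamic limit. For a weakly asymmetric exclusion process in $d\le3$ they proved that this error is Gaussian. Landim and Sethuraman \cite{LS} recently obtained the corresponding result for gradient exclusion processes with speed change. Both works are in the diffusive scaling. In the Euler scaling, the estimate of \cite{JM} gives an entropy of order $n^{d-1}$, which corresponds exactly to the size of the viscous terms. It bounds them, but it does not identify them.

In this article we identify them for every finite-range, irreducible lattice gas with a product invariant measure in $d\ge3$. No reversibility, gradient condition, monotonicity or smallness of the asymmetry is required. Theorem \ref{tNS} states that the conserved fields agree with the solution of the compressible Navier--Stokes equations up to $o(1/n)$, in $L^1$. It covers flows of any amplitude $a_n\in[1/n,1]$, on the time scale of their nonlinear evolution. At $a_n=1$ it gives the viscous correction to the Euler equations, and at $a_n=1/n$ it gives the low Mach number regime, sound waves included.

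The general plan goes back to \cite{Var,EMY,LOY}. One writes the current as a multiple of the density gradient plus a time derivative, and corrects the reference measure accordingly. This \emph{fluctuation-dissipation equation} was solved for simple exclusion in \cite{LY} by an expansion according to degree; see also the sector conditions of \cite{SVY,HTV}. Here we deduce it from a Liouville theorem, Lemma \ref{liou}, which needs no explicit form of the generator. After normal ordering, the generator splits into free transport of the conserved modes and a remainder that is bounded, in each degree, by Hardy's inequality. The transport is unbounded when the modes have different velocities, but it commutes with Fourier cutoffs. The second ingredient is a version of the main lemma of \cite{JM}, with their flows and double averages. It carries the quadratic part of the current to a mesoscopic scale at an arbitrarily small cost, and with a Gronwall constant that does not depend on that cost.

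The article is organized as follows. Section \ref{s2} contains the model and the results. In Section \ref{s3} we prove the main lemma, and in Section \ref{s4} we solve the fluctuation-dissipation equation. The entropy estimate is proved in Section \ref{s5} and the Navier--Stokes equations are derived in Section \ref{s6}. Section \ref{s7} discusses what remains open. Appendix \ref{sA} collects entropy inequalities, Appendix \ref{sB} contains some algebra, and Appendix \ref{sC} proves the Liouville theorem.

\subsection*{About notations}
Constants $C$ may change from line to line. They are uniform in $n$, in time, and in the chemical potential $\lambda$ on compact sets. In front of $\eps$, $1/R$ or the entropy, they do not depend on $\eps$ or $R$. Terms $o(\cdot)$ refer to $n\to\infty$ with all other parameters fixed. Repeated space indices $i,k$ are summed.

\section{Definitions and results}\label{s2}

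\subsection{The lattice gas}
Let $d\ge3$, let $S$ be a finite set and let $\pi$ be a strictly positive probability on $S$. The conserved quantities are given by a map $\xi:S\to\bb Z^m$ such that $1,\xi^1,\dots,\xi^m$ are linearly independent. For a configuration $\eta$ on $\bb Z^d$ or on $\bb T_n^d=\bb Z^d/n\bb Z^d$, write $\xi_x=\xi(\eta_x)$, and let $\tau_x$ be the translations. Fix a cube $Q_0$ and rates $c:S^{Q_0}\times S^{Q_0}\to[0,\infty)$. The generator is
\[
Lf(\eta)=\sum_x\sum_{\sigma\in S^{Q_0}}c\big((\tau_x\eta)|_{Q_0},\sigma\big)\big(f(\eta^{x,\sigma})-f(\eta)\big),
\]
where $\eta^{x,\sigma}$ equals $\sigma$ on $x+Q_0$ and $\eta$ elsewhere. We assume:
\begin{itemize}
\item[(A1)] every jump conserves $\sum_x\xi_x$;
\item[(A2)] the product measure $\nu=\pi^{\otimes\bb T_n^d}$ is invariant for all large $n$;
\item[(A3)] for every cube $B$ there is a cube $B'$ with the following property. Two configurations that agree outside $B$ and have the same value of $\sum_{x\in B}\xi_x$ are joined by a sequence of moves inside $B'$, each of them allowed in at least one direction.
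\end{itemize}
The adjoint $L^*$ of $L$ in $L^2(\nu)$ satisfies the same assumptions. Its associated objects are marked with a star.

\begin{remark}
The guiding example is the thermal lattice gas, of the type studied in \cite{EMY,BEM}. Here $S=\{0,1\}^{\mc V}$ for a finite set of velocities $\mc V\subset\bb Z^d$. Particles of velocity $v$ perform an exclusion process with drift $v$, and symmetric collisions conserve mass, momentum and energy, so that $m=d+2$. Any dynamics satisfying (A1) and (A2) also satisfies (A3) once we add, at an arbitrarily small fixed rate, conservative resampling in cubes of a large enough fixed size. This follows from the existence of finite Markov bases \cite{DS}.
\end{remark}

\subsection{Currents and transport coefficients}
For $\lambda\in\bb R^m$ let $\pi_\lambda\propto e^{\lambda\cdot\xi}\pi$, and let $E_\lambda$ be the expectation under the corresponding product measure, which is invariant. The map $\lambda\mapsto u=E_\lambda\xi_0$ is a diffeomorphism onto an open set $\mc U$. Its Jacobian is the covariance matrix $\chi$ of $\xi_0$. We use $\lambda$ and $u$ interchangeably as parameters.

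By (A1) there are local functions $j_i$ with $L\xi_0=\sum_i(\tau_{-e_i}j_i-j_i)$. Define
\[
J_i(u)=E_\lambda j_i,\qquad \hj_{i,\lambda}=j_i-J_i(u)-J_i'(u)\big(\tfrac12(\xi_0+\xi_{e_i})-u\big).
\]
The matrix $\sum_xe^{\mathrm ip\cdot x}\Cov(L\xi_0,\xi_x)$ has a nonpositive Hermitian part, and it equals $-\mathrm i\,p_iJ_i'\chi+O(|p|^2)$. This gives the Onsager relations (cf.\ \cite{TV})
\begin{equation}\label{ons}
J_i'\chi\ \text{ is symmetric},\qquad (J_i^*)'=-J_i'.
\end{equation}

For $G=(G_1,\dots,G_d)$ with $G_i\in\bb R^m$, set $\hj(G)=G_i\cdot\hj_i$. We use the formal sums
\[
\Xi_G=\sum_xx_iG_i\cdot\xi_x,\qquad\bar\psi=\sum_x\tau_x\psi\quad(\psi\text{ local}).
\]
For $w$ local, $\la w,\Xi_G+\bar\psi\ra$ denotes the sum of the covariances of $w$ with the terms of the series, and $\lla w,\psi\rra=\la w,\bar\psi\ra$. Notice that $\lla\hj_i,\xi_0\rra=0$.

\begin{theorem}\label{tGK}
For every $\lambda$, the Green--Kubo limit
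\begin{equation}\label{GK}
G\cdot KG'=-\la\hj(G),\Xi_{G'}\ra-\lim_{s\downarrow0}\int_0^\infty e^{-st}\lla e^{tL}\hj(G),\hj^*(G')\rra\,dt
\end{equation}
exists and is continuous in $\lambda$. Moreover, $G\cdot KG\ge c|G|^2$ for every $G$ of rank one, with $c>0$.
\end{theorem}

The matrices $D_{ik}=K_{ik}\chi^{-1}$ are the transport coefficients. For the thermal lattice gas they contain the viscosity and the heat conductivity.

\subsection{The Navier--Stokes equations and relative entropy}
The compressible Navier--Stokes equations of the model are
\begin{equation}\label{NS}
\partial_tu+\partial_iJ_i(u)=\frac1n\,\partial_i\big(D_{ik}(u)\partial_ku\big),\qquad y\in\bb T^d.
\end{equation}
Since we only know that $D$ is continuous, we allow a small residual in the viscous flux. Fix $T>0$ and amplitudes $a=a_n\in[1/n,1]$. We call $u^n:[0,T/a]\times\bb T^d\to\mc U$ a \emph{regular Navier--Stokes flow of amplitude $a$} if it takes values in a fixed compact set, its space-time derivatives of orders $1$ to $d+5$ are bounded by $Ca$, and
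\begin{equation}\label{NSr}
\begin{gathered}
\partial_tu^n+\dv J(u^n)=n^{-1}\dv q^n,\\
\|q^n-D(u^n)\nabla u^n\|_\infty=o(a),\qquad\|q^n(t)\|_{C^2}\le Ca\sqrt n.
\end{gathered}
\end{equation}

Let $\eta(t)$ be the process on $\bb T_n^d$ generated by $nL$, and let $\rho_t$ be its law. Write $u_x=u^n(t,x/n)$, $\lambda_x=\lambda(u_x)$ and $\zeta_x=\xi_x-u_x$. Let
\[
\mu_t=\bigotimes_x\pi_{\lambda_x},\qquad H_n(t)=H(\rho_t|\mu_t).
\]

\begin{theorem}\label{tH}
Let $u^n$ be a regular Navier--Stokes flow of amplitude $a$. If $H_n(0)=o(an^{d-1})$, then $\sup_{t\le T/a}H_n(t)=o(an^{d-1})$.
\end{theorem}

\subsection{The Navier--Stokes limit}
The following is our main result.

\begin{theorem}\label{tNS}
Let $u^n$ be a regular Navier--Stokes flow of amplitude $a$, and assume that $H_n(0)=o(n^{d-2})$. Then, for every smooth $f:\bb T^d\to\bb R^m$,
\[
\lim_{n\to\infty}\ \sup_{t\le T/a}\ n\,\bb E\Big|\frac1{n^d}\sum_xf\big(\tfrac xn\big)\cdot\xi_x(t)-\int f\cdot u^n(t,y)\,dy\Big|=0.
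\]
\end{theorem}

\begin{corollary}\label{cor}
Let $u$ be a smooth solution of the Euler equations $\partial_tu+\dv J(u)=0$ on $[0,T]$, and start the process from the product measure with profile $u(0,\cdot)$. Let $w\in C([0,T];H^{-1})$ solve
\[
\partial_tw+\partial_i\big(J_i'(u)w\big)=\partial_i\big(D_{ik}(u)\partial_ku\big),\qquad w(0)=0.
\]
Then, for every smooth $f$ and every $t\le T$,
\[
n\Big(\frac1{n^d}\sum_xf\big(\tfrac xn\big)\cdot\xi_x(t)-\int f\cdot u(t,y)\,dy\Big)\longrightarrow\int f\cdot w(t)\,dy\qquad\text{in }L^1.
\]
\end{corollary}

\begin{remark}
Regular flows also exist when $a_n\to0$. Take data $u_*+a_nv_0$ with $v_0$ smooth, and $q^n=K(u_*)\nabla\lambda(u^n)$. By Theorem \ref{tGK} the viscous term has a good sign, and the classical energy estimates for symmetric hyperbolic systems \cite{Maj} give the required bounds on $[0,T/a_n]$ for some $T>0$. For $a_n=1/n$ this is the scaling of \cite{EMY}, here with no restriction on the acoustic part of $v_0$.
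\end{remark}

\section{The main lemma}\label{s3}

Fix a cube $Q=[0,\kappa)^d$, with $\kappa\ge2$, containing a translate of $Q_0$ and so large that
\begin{equation}\label{coll}
\text{if $\textstyle\sum_{x\in Q}b(\eta_x)$ is a function of $\sum_{x\in Q}\xi_x$, then $b$ is affine in $\xi$.}
\end{equation}
Such a cube exists. The spaces of these functions $b$ decrease with $\kappa$, and an element of their intersection satisfies every integer relation satisfied by the vectors $(1,\xi(s))$, $s\in S$.

Let $\Pi_x$ be the conditional expectation given $\sum_{y\in x+Q}\xi_y$ and the configuration outside $x+Q$. It does not depend on $\lambda$. For $\rho=f\nu$ put
\[
\mc D_x(\rho)=\big\|\sqrt f-\Pi_x\sqrt f\big\|_{L^2(\nu)}^2,\qquad\mc D=\sum_x\mc D_x.
\]
By (A3) there is $c_0>0$ such that
\begin{equation}\label{gap}
c_0\mc D(\rho)\le-\int\sqrt f\,L\sqrt f\,d\nu.
\end{equation}
If $\Pi_xW=0$, then $E_\rho W=\int W\big(f-(\Pi_x\sqrt f)^2\big)d\nu$. By the Cauchy--Schwarz inequality, for every $\delta>0$,
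\begin{equation}\label{ibp}
|E_\rho W|\le\delta n\mc D_x(\rho)+\frac1{2\delta n}E_\rho\big[W^2+\Pi_xW^2\big].
\end{equation}
We say that $V$ is \emph{$\delta$-controlled by $U$} if $|E_\rho V|\le\delta n\mc D(\rho)+E_\rho U$ for every probability $\rho$. In this section, $H=H(\rho|\mu_t)$.

\subsection{Exact functions}
A local function $w$ is \emph{exact} if $E_\lambda w=0$ for all $\lambda$. Let $\mc N$ be the space of exact functions. It contains $L\psi$ for every local $\psi$, as well as the components of $\nabla_k\xi=\xi_{e_k}-\xi_0$. By Lemma \ref{rep}, $w$ is exact if and only if it has a finite representation
\begin{equation}\label{repr}
w=\sum_y\Phi^y,\qquad\Pi_y\Phi^y=0,\quad\Phi^y\text{ local}.
\end{equation}
Define $\|w\|_{-1}$ as the infimum of $\|\sum_y\tau_{-y}\Phi^y\|_{L^2(E_\lambda)}$ over these representations. This seminorm depends on $\lambda$, and $\|\tau_xw-w\|_{-1}=0$. Families indexed by $\lambda$ are always smooth, with values in a finite-dimensional space of local functions.

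\begin{lemma}\label{exact}
Let $w_\lambda=\sum_y\Phi^y_\lambda$ as in \eqref{repr}, let $|G_x|\le1$ and let $V=\sum_xG_x\tau_xw_{\lambda_x}$. Then $V$ is $\delta$-controlled by $Cn^{d-1}/\delta$. Assume in addition that $|G_{x+e_i}-G_x|\le C/n$ and that $\|\sum_y\tau_{-y}\Phi_\lambda^y\|_{L^2(E_\lambda)}\le\eps$. Then $V$ is $\delta$-controlled by a function $U$ such that
\[
E_\rho U\le C\big(\eps^2+o(1)\big)n^{d-1}/\delta\qquad\text{whenever }H=o(n^d).
\]
\end{lemma}

\begin{proof}
We have $V=\sum_xW_x$, where $W_x=\sum_yG_{x-y}\tau_{x-y}\Phi^y_{\lambda_{x-y}}$ and $\Pi_xW_x=0$. The first claim follows from \eqref{ibp}. In the second case, $W_x=G_x\tau_x\sum_y\tau_{-y}\Phi^y_{\lambda_x}+O(1/n)$, and we apply \eqref{lin} to $W_x^2+\Pi_xW_x^2$.
\end{proof}

\subsection{Quadratic terms}
For $R$ a power of $2$, let $p_R$ be the law of $(R,\dots,R)+Y+Y'$, with $Y,Y'$ independent and uniform on $\{0,\dots,R-1\}^d$. Let $g$ be a local function and $b$ a function of one site, both centered under $E_\lambda$. For $R$ large enough that $g$ is supported in $(-R,R)^d$, define
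\[
[g,b]_R=g\sum_zp_R(z)\,b(\eta_z).
\]
Moving mass along one coordinate at a time, we find a flow $\phi_R$ from $p_R$ to $p_{2R}$, supported in $[R,6R]^d$, with $|\phi_R|\le CR^{1-d}$. Therefore
\begin{equation}\label{flow}
[g,b]_R-[g,b]_{2R}=\sum_{z,i}\phi_R(z,i)\,g\,\big(b(\eta_z)-b(\eta_{z+e_i})\big).
\end{equation}
The term indexed by $z$ is annihilated by $\Pi_z$, and $\sum\phi_R^2\le CR^{2-d}$. Since $d\ge3$,
\begin{equation}\label{tail}
\big\|[g,b]_R-[g,b]_{R'}\big\|_{-1}\le CR^{-1/2}\qquad\text{for }R'\ge R.
\end{equation}

\begin{lemma}[Main lemma]\label{main}
Let $E_\lambda g_\lambda=0$, let $b_\lambda=b-E_\lambda b$ with $b$ fixed, and let $|G_x|\le1$. Fix $R$ and $\eps>0$, and let $\delta\ge\eps/a$. For $n$ large, $V=\sum_xG_x\tau_x[g_{\lambda_x},b_{\lambda_x}]_R$ is $\delta$-controlled by a function $U$ such that
\[
E_\rho U\le CH+\frac{Cn^{d-1}}{\delta R}+o(an^{d-1}).
\]
The constant $C$ does not depend on $R$, $\eps$ or $\delta$.
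\end{lemma}

\begin{proof}
Choose a power of two $\ell$ with $\ell^d\asymp(n/a)^{6/5}$. Then
\[
\ell\le Cn^{4/5},\qquad a\ell^2/n\to0,\qquad n^d/\ell^d=o(an^{d-1}).
\]
Let $g_x=G_x\tau_xg_{\lambda_x}$, and let $V^\ell$ be defined as $V$ with $\ell$ in place of $R$. By \eqref{flow},
\[
V-V^\ell=\sum_{y,i}h_{y,i}\big(b(\eta_y)-b(\eta_{y+e_i})\big),\qquad h=\sum_{R\le r<\ell}h^r,\quad h^r_{y,i}=\sum_z\phi_r(z,i)g_{y-z},
\]
where $r$ runs over powers of $2$. The function $h_{y,i}$ does not depend on the sites of $y+Q$. By \eqref{ibp}, $V$ is $\delta$-controlled by $U=C(\delta n)^{-1}\sum h_{y,i}^2+|V^\ell|$.

Under $\mu_t$, the variable $h^r_{y,i}$ has mean $O(ra/n)=O(r^{1-d/2})$, and it is subgaussian with variance $Cr^{2-d}$. Proposition \ref{pA} gives $E_\rho\sum_{y,i}(h^r_{y,i})^2\le C(r^{2-d}n^d+r^2H)$. Summing over $r$ with Minkowski's inequality, we obtain
\[
E_\rho\sum_{y,i}h_{y,i}^2\le C\big(n^d/R+\ell^2H\big),
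\]
and $\ell^2/(\delta n)\to0$.

It remains to estimate $V^\ell$. With $\tilde b_y=b_{\lambda_y}(\eta_y)$,
\[
V^\ell=\sum_xg_x\sum_zp_\ell(z)\tilde b_{x+z}+\sum_xc_xg_x,\qquad|c_x|\le Ca\ell/n.
\]
By \eqref{lin}, the second sum has $L^1(\rho)$ norm at most $CH+o(an^{d-1})$. Since $p_\ell$ is a convolution, the first sum can be rewritten as $\sum_x\bar g_x\bar b_x$, where $\bar g_x$ and $\bar b_x$ are averages of $g$ and $\tilde b$ over cubes of side $\ell$. Both are subgaussian with variance $C\ell^{-d}$ and have mean $O(\ell^{-d/2})$. By Proposition \ref{pA}, $E_\rho\sum_x|\bar g_x\bar b_x|\le C(H+n^d/\ell^d)$.
\end{proof}

\section{The fluctuation-dissipation equation}\label{s4}

In this section we work in equilibrium on $\bb Z^d$. For $\Psi=\Xi_G+\bar\psi$, define
\[
\mc E(\Psi)=\tfrac12E_\lambda\sum_\sigma c(\eta|_{Q_0},\sigma)\big(\Psi(\eta^{0,\sigma})-\Psi(\eta)\big)^2.
\]
This form is the same for $L$ and $L^*$, and $\mc E(\bar\psi)=-\lla\psi,L\psi\rra$. By (A3), $\|\Psi-\Pi_0\Psi\|^2\le C\mc E(\Psi)$. Moreover, $\la[g,b]_{R'},\Psi\ra=0$ for $R'$ large. Hence \eqref{repr} and \eqref{tail} give
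\begin{equation}\label{pair}
|\la w,\Psi\ra|\le C\|w\|_{-1}\mc E(\Psi)^{1/2},\qquad|\la[g,b]_R,\Psi\ra|\le CR^{-1/2}\mc E(\Psi)^{1/2}.
\end{equation}
For $\psi\in\mc N$, a summation by parts shows that
\begin{equation}\label{sbp}
\begin{gathered}
\la L\psi,\Xi_G\ra=\lla\psi,\hj^*(G)\rra,\qquad\la L^*\psi,\Xi_G\ra=\lla\psi,\hj(G)\rra,\\
\lla\psi,\hj(G)+\hj^*(G)\rra=-2\mc E(\Xi_G,\bar\psi).
\end{gathered}
\end{equation}

By Lemma \ref{dec} there is a fixed finite sum $\mc S_{R,\lambda}(G)$ of terms $[g_\lambda,b_\lambda]_R$, linear in $G$, such that $\hj_\lambda(G)-\mc S_{R,\lambda}(G)$ is exact for every large $R$. By \eqref{pair}, it follows that $|\lla\hj(G),\psi\rra|\le C|G|\mc E(\bar\psi)^{1/2}$. The same holds for $\hj^*$.

The key step is the following result, proved in Appendix \ref{sC}.

\begin{lemma}[Liouville lemma]\label{liou}
Let $\Lambda$ be a linear functional on $\mc N$, continuous for $\|\cdot\|_{-1}$. If $\Lambda$ vanishes on $L\mc N$ and on the components of $\nabla\xi$, then $\Lambda=0$.
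\end{lemma}

\begin{lemma}\label{fdt}
There is a continuous function $D(\lambda)$ with the following property. Given $\eps>0$ and a compact set of values of $\lambda$, there are $R\ge\eps^{-2}$ and smooth families $D^\eps$, $\psi_\lambda(G)\in\mc N$ and $\Phi^y_\lambda(G)$, linear in $G$, with $\Pi_y\Phi^y=0$, such that
\begin{equation}\label{FD}
\hj_\lambda(G)=\mc S_{R,\lambda}(G)-G\cdot D^\eps(\lambda)\nabla\xi+L\psi_\lambda(G)+\sum_y\Phi^y_\lambda(G).
\end{equation}
For $|G|\le1$ they satisfy
\[
|D^\eps-D|\le\eps,\qquad\Big\|\sum_y\tau_{-y}\Phi^y_\lambda(G)\Big\|_{L^2(E_\lambda)}\le\eps,\qquad\mc E(\bar\psi_\lambda(G))\le C,
\]
with $C$ independent of $\eps$.
\end{lemma}

\begin{proof}
For $\alpha\in\bb R^{dm}$ and $\psi\in\mc N$ we claim that
\begin{equation}\label{apri}
|\alpha|+\mc E(\bar\psi)^{1/2}\le C\|\alpha\cdot\nabla\xi-L\psi\|_{-1}.
\end{equation}
Pairing with $\bar\psi$ gives $\mc E(\bar\psi)$, and pairing with $\Xi_G$ gives $\alpha_k\cdot\chi G_k-\lla\psi,\hj^*(G)\rra$. The claim follows from \eqref{pair}.

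By Lemma \ref{liou} and the Hahn--Banach theorem, the functions $\alpha\cdot\nabla\xi-L\psi$ are dense in $\mc N$. By \eqref{apri}, each $w\in\mc N$ therefore has a unique coefficient $\alpha_\lambda(w)$ with
\[
\inf_{\psi\in\mc N}\|w+\alpha_\lambda(w)\cdot\nabla\xi-L\psi\|_{-1}=0,
\]
and $|\alpha_\lambda(w)|\le C\|w\|_{-1}$. A representation \eqref{repr} with small norm at $\lambda_0$ has small norm near $\lambda_0$. So \eqref{apri} also shows that $\alpha_\lambda(w)$ is continuous in $\lambda$.

Take $w=\hj_\lambda(G)-\mc S_{R,\lambda}(G)$. By \eqref{tail}, its coefficient converges locally uniformly as $R\to\infty$, and the limit defines $G\cdot D(\lambda)$. Now fix $R$ large. Near each $\lambda_0$ we obtain \eqref{FD} with constant $D^\eps$ and $\psi$. We glue these identities with a partition of unity. The bound on $\mc E(\bar\psi)$ follows from \eqref{apri} and \eqref{tail}.
\end{proof}

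The lemma also applies to $L^*$. Put $K=D\chi$ and $K^*=D^*\chi$, and let $(K^{*\top})_{ki}=(K^*_{ik})^\top$.

\begin{lemma}\label{ident}
For $|G|\le1$,
\begin{equation}\label{energy}
G\cdot K^*G=\mc E\big(\Xi_G-\bar\psi^*(G)\big)-\mc E(\Xi_G)-\la\hj^*(G),\Xi_G\ra+O(\eps),
\end{equation}
and the same holds without stars. Moreover, $A=K-K^{*\top}$ is smooth in $\lambda$ and satisfies $A_{ik}=-A_{ki}$.
\end{lemma}

\begin{proof}
To get \eqref{energy}, pair the starred version of \eqref{FD} with $\Xi_G-\bar\psi^*(G)$, and use \eqref{pair} and \eqref{sbp}. Next, pairing \eqref{FD} with $\Xi_{G'}$ gives
\begin{equation}\label{Kpsi}
G\cdot KG'=-\la\hj(G),\Xi_{G'}\ra+\lla\psi(G),\hj^*(G')\rra+O(\eps).
\end{equation}
The last bracket equals $\lla\psi(G),L^*\psi^*(G')\rra+O(\eps)$. This expression is unchanged if we exchange $(L,G)$ with $(L^*,G')$. Therefore
\[
G\cdot AG'=\la\hj^*(G'),\Xi_G\ra-\la\hj(G),\Xi_{G'}\ra,
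\]
which is smooth in $\lambda$. For $G=p\otimes\alpha$ and $G'=p\otimes\beta$, a summation by parts gives
\begin{equation}\label{mom}
\la\hj(G),\Xi_{G'}\ra=-\tfrac12\sum_x(p\cdot x)^2\Cov(\alpha\cdot L\xi_0,\beta\cdot\xi_x).
\end{equation}
The right-hand side is invariant under the same exchange. So $p_ip_kA_{ik}=0$ for all $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tGK}]
The operators $e^{tL}$ form a contraction semigroup for $\lla\cdot,\cdot\rra$, with the local functions as a core. Write $\hj(G)=L\psi+w$ according to \eqref{FD}. By \eqref{pair}, $|\lla w,F\rra|\le C\eps\,\mc E(\bar F)^{1/2}$. We have
\[
(s-L)^{-1}\hj(G)=-\psi+s(s-L)^{-1}\psi+(s-L)^{-1}w.
\]
The last two terms have energy $\mc E$ at most $s\lla\psi,\psi\rra$ and $C\eps^2$, respectively. Pair with $\hj^*(G')$, let $s\to0$ and then $\eps\to0$. Comparing with \eqref{Kpsi}, we obtain \eqref{GK}.

If $G$ has rank one, \eqref{mom} gives $\la\hj(G),\Xi_G\ra=-\mc E(\Xi_G)$. By \eqref{energy}, $G\cdot KG=\mc E(\Xi_G-\bar\psi)+O(\eps)$. Finally, $\chi G_k=\la\nabla_k\xi,\Xi_G-\bar\psi\ra$, so \eqref{pair} gives $\mc E(\Xi_G-\bar\psi)\ge c|G|^2$.
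\end{proof}

\section{The entropy inequality}\label{s5}

\subsection{Action of the generator}
For a smooth $f$, let $f_x=f(x/n)$ and $\nabla^n_if_x=n(f_{x+e_i}-f_x)$. Let $|f|_*$ bound the space derivatives of $f$ of orders $1$ to $3$. Define $\mc J(G)=\sum_x\tau_x\hj_{\lambda_x}(G_x)$. Then
\begin{equation}\label{gen}
\begin{split}
nL\sum_xf_x\cdot\xi_x={}&\mc J(\nabla^nf)+n^d\int\partial_if\cdot J_i(u^n)\,dy+\sum_x\partial_if\cdot J_i'(u_x)\zeta_x\\
&+\sum_xc_x\cdot\zeta_x+O\big(|f|_*an^{d-2}\big),\qquad|c_x|\le C|f|_*a/n,
\end{split}
\end{equation}
with deterministic $c_x$. Indeed, the left-hand side is $\sum_x\nabla_i^nf_x\cdot\tau_xj_i$, and
\[
\tau_xj_i=\tau_x\hj_{i,\lambda_x}+\tfrac12\big(J_i(u_x)+J_i(u_{x+e_i})\big)+\tfrac12J_i'(u_x)(\zeta_x+\zeta_{x+e_i})+O(a^2/n^2).
\]
Summation by parts produces centered differences of $f$. The stated errors follow because $a\ge1/n$, and because we may subtract from $J_i(u^n)$ a constant that makes it $O(a)$.

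Let $\Theta_t=\log(d\mu_t/d\nu)$, which is $\sum_x\lambda_x\cdot\xi_x$ up to a constant. By \eqref{ons}, $J_i$ is a gradient in the variable $\lambda$, so the integral in \eqref{gen} vanishes for $f=\lambda$. Moreover, $\partial_t\Theta=\sum_x\partial_t\lambda\cdot\zeta_x$. By \eqref{ons}, \eqref{NSr} and a summation by parts,
\begin{equation}\label{dt}
\partial_t\Theta=-\sum_x\partial_i\lambda\cdot J_i'(u_x)\zeta_x-\sum_x\chi^{-1}q^n_k\cdot(\zeta_{x+e_k}-\zeta_x)+\sum_xc_x\cdot\zeta_x,
\end{equation}
where now
\begin{equation}\label{cx}
|c_x|\le C\big(a^2/n+an^{-3/2}\big).
\end{equation}

For $\rho=f\nu$ let $I(\rho)=-\int fL\log f\,d\nu$. By \eqref{gap} and the inequality $\log s\le2(\sqrt s-1)$, we have $I\ge2c_0\mc D$. The entropy balance reads
\begin{equation}\label{bal}
H_n(t)-H_n(0)+n\int_0^tI(\rho_s)\,ds=\bb E\Sigma_t=-\int_0^t\bb E\big[(\partial_s+nL)\Theta_s\big]ds,
\end{equation}
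where $\Sigma_t=\Theta_0(\eta(0))-\Theta_t(\eta(t))$.

\subsection{A first bound}
Let $G=\nabla^n\lambda$, so that $|G|\le Ca$. Adding \eqref{gen} and \eqref{dt}, the terms with $J_i'$ cancel. Split $\hj$ into $\mc S_R$ and an exact function, with $R$ fixed. Write $\zeta_{x+e_k}-\zeta_x=\tau_x\nabla_k\xi+O(a/n)$. Lemmas \ref{exact} and \ref{main}, with $\delta$ a small multiple of $1/a$, together with \eqref{lin}, give
\[
\big|\bb E(\partial_t+nL)\Theta_t\big|\le c_0n\mc D(\rho_t)+CaH_n(t)+Ca^2n^{d-1}.
\]
By \eqref{bal} and Gronwall's lemma, for all $t\le T/a$,
\begin{equation}\label{crude}
H_n(t)+n\int_0^t\mc D(\rho_s)\,ds+|\bb E\Sigma_t|\le Can^{d-1}.
\end{equation}

\subsection{Proof of Theorem \ref{tH}}
To improve \eqref{crude}, we must match the entropy production with the dissipation. For any function $\tilde\Theta$, put $g=fe^{-\tilde\Theta}$. Since $gL\log g\le Lg$,
\begin{equation}\label{dual}
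-I(\rho)\le E_\rho\big[L\tilde\Theta+e^{-\tilde\Theta}L^*e^{\tilde\Theta}\big].
\end{equation}
Fix $\eps>0$ and choose
\[
\tilde\Theta=\Theta-\frac1n\sum_x\tau_x\psi^*_{\lambda_x}(G_x).
\]
A jump changes $\tilde\Theta$ by $O(a/n)$. With $\Gamma^*$ the carr\'e du champ of $L^*$, \eqref{bal} and \eqref{dual} give
\begin{equation}\label{yau}
H_n'(t)\le\bb E\Big[nL(\tilde\Theta-\Theta)+\tfrac n2\Gamma^*\tilde\Theta+nL^*\tilde\Theta-\partial_t\Theta\Big]+O(a^3n^{d-2}).
\end{equation}
Call a term \emph{negligible} if the integral of its expectation over $[0,t]$ is $o(an^{d-1})$, uniformly in $t\le T/a$. By \eqref{lin} and \eqref{crude}, the sums $\sum_xc_x\cdot\zeta_x$ with $c_x$ as in \eqref{cx} are negligible. We now examine the terms of \eqref{yau}.

\emph{The first term is negligible.} By Dynkin's formula it produces boundary values of $\tilde\Theta-\Theta$, which are $o(an^{d-1})$ by \eqref{lin}, and the integral of $\partial_t(\tilde\Theta-\Theta)$. The latter is a sum of exact functions with coefficients $O(a/n)$. It is negligible by Lemma \ref{exact}, with $\delta=1/a$, and \eqref{crude}.

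\emph{The second term.} By \eqref{lin}, up to negligible terms it equals
\begin{equation}\label{det1}
\frac1n\sum_x\mc E_{\lambda_x}\big(\Xi_{G_x}-\bar\psi^*_{\lambda_x}(G_x)\big).
\end{equation}

\emph{The last two terms.} We use \eqref{gen} for $L^*$, together with \eqref{dt}. By \eqref{ons}, the terms with $J_i'$ cancel again. Insert the starred version of \eqref{FD}. The function $L^*\psi^*$ cancels against the corrector in $\tilde\Theta$. Up to negligible terms, what remains is
\begin{equation}\label{rest}
V-\frac1n\sum_xG_x\cdot D^{*\eps}\nabla u^n+\sum_x\big(\chi^{-1}q^n_k-(D^{*\eps}_{ik})^\top G_{x,i}\big)\cdot(\zeta_{x+e_k}-\zeta_x),
\end{equation}
where $V$ collects the contributions of $\mc S_R^*$ and $\Phi^{*y}$. Lemmas \ref{exact} and \ref{main} with $\delta=\eps/a$, and the bound $R\ge\eps^{-2}$, give
\[
|\bb EV|\le CaH_n(t)+C\eps n\mc D(\rho_t)+(C\eps+o(1))a^2n^{d-1}.
\]

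The coefficient in the last sum of \eqref{rest} equals $\chi^{-1}A_{ki}\partial_i\lambda+O(\eps a)$, by \eqref{NSr} and Lemma \ref{ident}. By Lemma \ref{exact} with $\delta=1/a$, the error contributes at most $C\eps(n\mc D(\rho_t)+a^2n^{d-1})$. Since $A$ is antisymmetric in $(k,i)$, the divergence of $\chi^{-1}A\nabla\lambda$ is $O(a^2)$. After a summation by parts, its contribution is therefore negligible.

\emph{The deterministic terms cancel.} Since $\nabla u^n=\chi\nabla\lambda$, \eqref{energy} shows that the sum of \eqref{det1} and the middle term of \eqref{rest} is
\begin{equation}\label{det2}
\frac1n\sum_x\Big(\mc E_{\lambda_x}(\Xi_{G_x})+\la\hj^*_{\lambda_x}(G_x),\Xi_{G_x}\ra\Big)+O(\eps a^2n^{d-1}).
\end{equation}
By invariance of $\nu$, we have $E_{\mu_t}[e^{-\Theta}L^*e^\Theta]=0$. Expand this identity to second order, using \eqref{gen} and
\[
E_{\mu_t}\big[\tau_x\hj^*_{\lambda_x}(G_x)\big]=n^{-1}\la\hj^*_{\lambda_x}(G_x),\Xi_{G_x}\ra+O(a^2/n^2).
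\]
It follows that the first term of \eqref{det2} is $o(a^2n^{d-1})$.

Integrating \eqref{yau} and using \eqref{crude}, we conclude that
\[
H_n(t)\le H_n(0)+Ca\int_0^tH_n(s)\,ds+(C\eps+o(1))an^{d-1},
\]
with $C$ independent of $\eps$. Gronwall's lemma finishes the proof. \qed

\section{Proof of Theorem \ref{tNS}}\label{s6}

Since $a\ge1/n$, Theorem \ref{tH} applies. Fix $t\le T/a$ and let $f_s$, $s\le t$, solve
\[
\partial_sf+J_i'(u^n)^\top\partial_if=0,\qquad f_t=f.
\]
This system is symmetrized by $\chi(u^n)$, and the derivatives of its coefficients are $O(a)$. Hence $\|f_s\|_{C^3}\le C$. Let $X_s=\sum_xf_s(x/n)\cdot\zeta_x(s)$. Riemann sums of $f\cdot u^n$ have error $O(n^{-2})$, so it is enough to prove that $\bb E|X_t|=o(n^{d-1})$. By \eqref{lin} and the hypothesis on $H_n(0)$, we have $\bb E|X_0|=o(n^{d-1})$.

Let $G=\nabla^nf_s$. Dynkin's formula, \eqref{gen} and \eqref{NSr} give
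\begin{equation}\label{dyn}
X_t-X_0=\int_0^t\Big(\mc J(G)+\frac1n\sum_x\partial_if\cdot q_i^n\Big)ds+M_t+\mc R_t.
\end{equation}
Here $M$ is a martingale with $\bb EM_t^2\le Cn^{d-1}/a\le Cn^d$, and $\bb E|\mc R_t|=o(n^{d-1})$ by \eqref{lin}.

Fix $\eps>0$ and let $\Psi_s=\sum_x\tau_x\psi_{\lambda_x}(G_x)$. By \eqref{FD},
\begin{equation}\label{split}
\mc J(G)=V_s+\frac1n(\partial_s+nL)\Psi_s-\sum_xG_x\cdot D^\eps\tau_x\nabla\xi,
\end{equation}
where $V_s$ collects $-n^{-1}\partial_s\Psi_s$ and the contributions of $\mc S_R$ and $\Phi^y$. We treat the three terms in turn.

By Lemmas \ref{exact} and \ref{main}, $V_s$ is $C\eps/a$-controlled by a function $U_s$ with
\[
\bb EU_s\le CH_n(s)+(C\eps+o(1))an^{d-1}.
\]
Lemma \ref{fk}, \eqref{crude} and Theorem \ref{tH} now give
\[
\bb E\Big|\int_0^tV_s\,ds\Big|\le(C\eps+o(1))n^{d-1}.
\]

The integral of the second term of \eqref{split} equals $n^{-1}(\Psi_t-\Psi_0)$ minus a martingale of variance $O(n^d)$. By \eqref{lin}, it is $o(n^{d-1})$ in $L^1$.

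In the third term, write $\tau_x\nabla_k\xi=(u_{x+e_k}-u_x)+(\zeta_{x+e_k}-\zeta_x)$. The deterministic part cancels the sum with $q^n$ in \eqref{dyn}, up to $(C\eps+o(1))an^{d-1}$. After a summation by parts, the random part is a sum of the $\zeta_x$ with coefficients $O(1/n)$. By \eqref{lin} and Theorem \ref{tH}, its $L^1$ norm is $o(a^{1/2}n^{d-3/2})$, which is $o(an^{d-1})$.

Since $t\le T/a$, we obtain $\bb E|X_t|\le(C\eps+o(1))n^{d-1}$, uniformly in $t$. As $\eps$ is arbitrary, the theorem is proved. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
Take smooth functions $\tilde q_n$ converging uniformly to $D(u)\nabla u$. Let $w_n$ solve $\partial_tw_n+\partial_i(J_i'(u)w_n)=\dv\tilde q_n$ with $w_n(0)=0$. Then $w_n\to w$ in $C([0,T];H^{-1})$. If the approximation is slow enough, the $C^{d+5}$ norms of $\tilde q_n$ and $w_n$ are at most $n^{1/4}$. Then $u^n=u+w_n/n$ is a regular Navier--Stokes flow of amplitude $1$, with
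\[
q^n=\tilde q_n+n\big(J(u^n)-J(u)-J'(u)w_n/n\big),
\]
and $H_n(0)=0$. Apply Theorem \ref{tNS}.
\end{proof}

\section{Discussion and concluding remarks}\label{s7}

\subsection{The dimension}
The assumption $d\ge3$ enters through \eqref{tail} and through Hardy's inequality, and it cannot be dropped. The Green--Kubo integral diverges for asymmetric exclusion in $d=1,2$ \cite{LQSY}, and for two-dimensional lattice gases with collisions \cite{LRY}.

\subsection{Gaussian fluctuations}
By Corollary \ref{cor}, the fluctuation field centered at the Euler solution, with its usual normalization $n^{-d/2}$, behaves like $n^{d/2-1}w$. Hence a central limit theorem with the centering of \cite{JM} is false in this scaling whenever $w\ne0$, and the leading deviation is deterministic. A central limit theorem around the exact mean would require precision $n^{-d/2}$. We do not prove it here. Our proof of Lemma \ref{fdt} gives no rate.

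\subsection{Other limitations}
We treat smooth flows only. The product structure and the finiteness of $S$ are used in Appendices \ref{sB} and \ref{sC}, so Hamiltonian systems with conservative noise are not covered. We also do not know whether $D$ is differentiable, since the transport operator of Appendix \ref{sC} is unbounded and depends on $\lambda$.

\appendix

\section{Entropy and concentration inequalities}\label{sA}

The next estimate follows from the entropy inequality after splitting $\bb T_n^d$ into sparse sets. See the appendix on entropy and concentration inequalities in \cite{JM}.

\begin{proposition}\label{pA}
Let $\mu$ be a product measure. Let $Y_x$ depend on the sites within distance $r\le n/8$ of $x$, and assume that $E_\mu e^{|Y_x|}\le3$. Then $E_\rho\sum_x|Y_x|\le C(r^dH(\rho|\mu)+n^d)$.
\end{proposition}

By Hoeffding's lemma, a sum $\sum_xc_x\tau_xw_x$ of centered bounded functions of fixed range is subgaussian with variance $C\sum_xc_x^2$. Proposition \ref{pA} thus applies to suitable multiples of squares and products of such sums. For a smooth family $w_\lambda$ and $|c_x|\le1$, the entropy inequality also gives
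\begin{equation}\label{lin}
E_\rho\Big|\sum_xc_x\big(\tau_xw_{\lambda_x}-E_{\lambda_x}w_{\lambda_x}\big)\Big|\le C\sqrt{n^d\big(H(\rho|\mu_t)+1\big)}+Can^{d-1}.
\end{equation}
The last term comes from the variation of $\lambda$ on the support of $w$. It is absent when $w$ depends on one site.

\begin{lemma}\label{fk}
If $V_s$ is $\delta$-controlled by $U_s$ for all $s\le t$, then
\[
\bb E\Big|\int_0^tV_s\,ds\Big|\le\int_0^t\bb EU_s\,ds+\frac\delta{c_0}\Big(\tfrac12\bb E\Sigma_t+H_n(0)+\log2\Big).
\]
\end{lemma}

\begin{proof}
Let $W_s=c_0(\pm V_s-U_s)/\delta$. By \eqref{gap}, the quadratic form of $nL+W_s$ in $L^2(\nu)$ is nonpositive. So the Feynman--Kac propagator is a contraction. Its matrix element between the unit vectors $e^{\Theta_0/2}$ and $e^{\Theta_t/2}$ gives
\[
\bb E_{\mu_0}\exp\Big\{\int_0^tW_s\,ds-\tfrac12\Sigma_t\Big\}\le1.
\]
Add the bounds for the two signs and apply the entropy inequality on path space. There the relative entropy of the two laws is $H_n(0)$.
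\end{proof}

\section{Exact functions and polynomials}\label{sB}

\begin{lemma}\label{rep}
A local function is exact if and only if it has a representation \eqref{repr}.
\end{lemma}

\begin{proof}
Sufficiency is clear. Let $w$ be exact and supported in a cube $B$. By linear independence of exponentials, its conditional expectation given $\sum_B\xi_x$ vanishes. Take a much larger cube $B'$. By (A3), a function on $S^{B'}$ that is fixed by all the $\Pi_y$ acting in $B'$ depends on $\eta|_B$ only through $\sum_B\xi_x$. Hence $w$ is orthogonal to all such functions, and it lies in the sum of the ranges of the projections $1-\Pi_y$.
\end{proof}

For $w$ local, let $P_w(p)$ be its expectation under the product measure with marginal $p$. This is a polynomial on the affine space of signed measures on $S$ with mass one, and every polynomial arises in this way. Let $\mc I$ be the ideal of the polynomials that vanish at every $\pi_\lambda$. Thus $w$ is exact if and only if $P_w\in\mc I$. Fix $\lambda$ and let $\mathfrak m$ be the ideal of the polynomials that vanish at $\pi_\lambda$.

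\begin{lemma}\label{alg}
The differentials at $\pi_\lambda$ of the polynomials $P_w$, with $w$ exact and supported in $Q$, span the conormal space of the manifold $\{\pi_{\lambda'}\}$. Moreover, $\mc I\cap\mathfrak m^2=\mathfrak m\mc I$.
\end{lemma}

\begin{proof}
For $b$ centered, the derivative of $P_w$ in the direction $b\pi_\lambda$ is $E_\lambda[w\sum_Qb(\eta_x)]$. Suppose it vanishes for all $w=v-\Pi_0v$. Then $b$ is affine in $\xi$ by \eqref{coll}, which means that the direction is tangent. This proves the first claim.

The ideal $\mc I$ is prime, because $\pi_\lambda$ is analytic in $\lambda$. Its height is $h=|S|-1-m$, because $\pi_\lambda$ is a rational function of $e^{\lambda_1},\dots,e^{\lambda_m}$ and $\mc U$ is open. Choose $P_1,\dots,P_h\in\mc I$ with independent differentials. In the regular local ring at $\mathfrak m$ they generate a prime ideal of height $h$, so they generate $\mc I$ there. Given $P\in\mc I$, we can therefore write $FP=\sum_rF_rP_r$ with polynomials $F,F_r$ and $F(\pi_\lambda)=1$. If $P\in\mathfrak m^2$, then each $F_r$ belongs to $\mathfrak m$. Hence $P=\sum_rF_rP_r+(1-F)P\in\mathfrak m\mc I$.
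\end{proof}

\begin{lemma}\label{dec}
Let $E_\lambda w_\lambda=0$ and $\lla w_\lambda,\xi_0\rra=0$, and put $b_{s,\lambda}=\mathbf 1_{\{s\}}-\pi_\lambda(s)$. There are smooth centered families $g_{s,\lambda}$ such that $w_\lambda-\sum_{s\in S}[g_{s,\lambda},b_{s,\lambda}]_R$ is exact for all large $R$.
\end{lemma}

\begin{proof}
The differential of $P_{w_\lambda}$ at $\pi_\lambda$ is conormal. By Lemma \ref{alg} we can cancel it by subtracting an element of $\mc I$. The choice can be made smoothly in $\lambda$, since the rank involved is constant. The remainder belongs to $\mathfrak m^2$, so it has the form $\sum_sP_{g_s}P_{b_s}$ with $P_{g_s}\in\mathfrak m$. Finally, $P_{[g,b]_R}=P_gP_b$.
\end{proof}

\section{Proof of the Liouville lemma}\label{sC}

Fix $\lambda$, and let $\Lambda$ be as in Lemma \ref{liou}. It is translation invariant. By continuity, there is $Z\in L^2(E_\lambda)$ with $\Pi_0Z=0$ such that $\Lambda(\Phi)=E_\lambda[\Phi Z]$ whenever $\Pi_0\Phi=0$. We must show that $Z=0$.

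Let $1,\varphi_1,\dots,\varphi_{|S|-1}$ be an orthonormal basis of $L^2(\pi_\lambda)$ such that $\varphi_1,\dots,\varphi_m$ span the components of $\xi-u$. We call the labels $\alpha\le m$ \emph{conserved}. For a finite set $A$ of pairs $(x,\alpha)$ with distinct sites, let $\varphi_A=\prod_{(x,\alpha)\in A}\varphi_\alpha(\eta_x)$. Its \emph{degree} is $|A|$. We identify a formal series $\sum_AF_A\varphi_A$ with its coefficients, and write $F_k$ for its part of degree $k$. Let $T_b$ be the exchange of the two sites of a bond $b$, and let $T_i=T_{\{0,e_i\}}$.

\subsection*{Step 1: a potential for $\Lambda$}
Fix a multiset of $k\ge2$ labels. On the sets with these labels, the relation $\Psi_A-\Psi_{A'}=\Lambda(\varphi_A-\varphi_{A'})$ defines $\Psi_A$ up to a constant. The differences
\[
\Psi_A-\Psi_{T_iA}=E_\lambda[\varphi_A(Z-T_iZ)]
\]
are square summable in $A$. The difference $\Psi_{A+e_i}-\Psi_A$ does not depend on $A$. It is a sum of boundedly many differences across bonds, and there are infinitely many shapes $A$, so it vanishes.

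Thus $\Psi_k$ is a function of finite Dirichlet energy on $(\bb Z^d)^k/\bb Z^d\simeq\bb Z^{d(k-1)}$ minus the diagonals. Extend it to each diagonal point by its value at a nearest off-diagonal point. The energy remains finite. Since $d(k-1)\ge3$, there is a unique choice of the constant for which $\Psi_k$ is a limit in energy of finitely supported functions. With this choice it tends to zero at infinity. For such limits, Hardy's inequality in the variable $x_r-x_s$ shows that the restriction to any set $\{x_r-x_s=z\}$ is bounded from the energy norm to $\ell^2$. In particular we may, and do, redefine $\Psi_k$ to be zero on the diagonals.

In degree zero, and for conserved labels in degree one, put $\Psi_A=0$. For $\alpha>m$, Lemma \ref{alg} provides an exact function $w_\alpha$ equal to $\varphi_\alpha(\eta_0)$ plus terms of degree at least two. Define $\Psi_{(x,\alpha)}$, independent of $x$, by $\Lambda(w_\alpha)=\la w_\alpha,\Psi\ra$. We claim that
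\begin{equation}\label{pot}
\Lambda(w)=\la w,\Psi\ra\qquad\text{for all }w\in\mc N.
\end{equation}

The two sides agree on $\varphi_A-\varphi_{A'}$ whenever $A$ and $A'$ have the same labels. In degree one this follows from $\Lambda(\nabla\xi)=0$, or by considering $\tau_xw_\alpha-w_\alpha$. Their difference therefore depends only on $P_w\in\mc I$, and it vanishes on the $P_{w_\alpha}$. By Lemma \ref{alg}, it remains to consider $P_wP_b$ with $w$ exact and $b$ centered. This is the polynomial of $[w,b]_R$ for every large $R$. As $R\to\infty$, we have $\|[w,b]_R\|_{-1}\le CR^{-d/2}$, and $\la[w,b]_R,\Psi\ra\to0$ by the decay of $\Psi$. This proves \eqref{pot}. In particular, $\Psi-\Pi_0\Psi=Z$.

Next,
\begin{equation}\label{harm}
\la L\psi,\Psi\ra=0\qquad\text{for every local }\psi.
\end{equation}
This holds for exact $\psi$ by assumption, and for $\psi=\xi_x$ by translation invariance of $\Psi$. By Lemma \ref{dec}, it is enough to check that $\|L[g,b]_R\|_{-1}\to0$. For $R$ large,
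\[
L[g,b]_R=[Lg,b]_R+\sum_zp_R(z)\,g\,\tau_z\big(Lb(\eta_0)\big).
\]
Since $Lg$ and $Lb(\eta_0)$ are exact, both terms have seminorm $O(R^{-d/2})$.

\subsection*{Step 2: bounds in each degree}
Let $c_B\varphi_A=\varphi_{A\setminus B}$ if $B\subset A$, and $c_B\varphi_A=0$ otherwise. We call \emph{differences} the translates of the following finitely many operators:
\begin{itemize}
\item $c_{(e_i,\alpha)}-c_{(0,\alpha)}$;
\item $c_{(0,\alpha)}$ with $\alpha>m$;
\item $c_B$ with $|B|\ge2$ and $B\subset Q$.
\end{itemize}
Let $\mathsf e_k=\sum_{|k'-k|\le2|Q|}\|Z_{k'}\|^2$, which is summable in $k$. We claim that every difference $\partial$ satisfies
\begin{equation}\label{hardy}
\|\partial\Psi_k\|^2\le Ck\,\mathsf e_k,\qquad C\text{ independent of }k.
\end{equation}

Let $n_x$ be the projection onto the monomials containing the site $x$. Let $F$ be translation invariant of degree $k$, with finitely many nonzero coefficients modulo translations. Put $h(y)=\|n_yn_0F\|$. If the bond $b=\{y,y'\}$ does not contain $0$, then $|h(y)-h(y')|\le\|n_0(F-T_bF)\|$. The graph $\bb Z^d\setminus\{0\}$ is transient, so
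\[
h(y)^2\le C_y\sum_b\|n_0(F-T_bF)\|^2=C_yk\sum_i\|F-T_iF\|^2.
\]
By approximation this holds for $F=\Psi_k$. It proves \eqref{hardy} for the third type.

For the first two types, located in $Q$, every function $F$ on $S^Q$ satisfies
\[
\|\partial F\|\le C\|F-\Pi_0F\|+C\sum_{B\subset Q,\,|B|=2}\|c_BF\|.
\]
Indeed, the space is finite-dimensional. If the right-hand side vanishes, then $F$ is affine in $\sum_Q\xi_x$ by \eqref{coll}, and $\partial F=0$. Apply this inequality to the coefficient in $\Psi$ of each monomial supported outside $Q$. Summing over those of degree between $k-|Q|$ and $k$ gives \eqref{hardy}.

\subsection*{Step 3: normal ordering}
The operators $1$, $c^*_\alpha$, $c_\beta$ and $c_\alpha^*c_\beta$ form a basis of the operators on one site. Therefore
\[
L=\sum_{A,B}\mathsf k(A,B)\,c_A^*c_B,
\]
where $\mathsf k$ is translation invariant and vanishes unless the sites of $A\cup B$ lie in a translate of $Q$. Since $L1=L^*1=0$, the terms with $A$ or $B$ empty vanish. If $|A|=1$ or $|B|=1$, then $\mathsf k(A,B)=E_\lambda[\varphi_AL\varphi_B]$. As both $L$ and $L^*$ are conservative,
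\begin{equation}\label{ward}
\sum_x\mathsf k\big(A,(x,\alpha)\big)=\sum_x\mathsf k\big((x,\alpha),B\big)=0\qquad\text{for }\alpha\le m.
\end{equation}

Let $F$ be a translation invariant series and let $F'=\bar\psi$ with $\psi$ local. Then $\la L\psi,F\ra$ is the sum of $\mathsf k(A,B)\la c_AF,c_BF'\ra$ over the pairs $(A,B)$ modulo translations. By \eqref{ward}, these terms can be regrouped into inner products $\la\partial F,\partial'F'\ra$ of differences. The only exception is the block in which $A$ and $B$ each consist of one conserved label. In that block the kernel has sum zero, and by \eqref{ons} its first moments $M^i_{\alpha\beta}$ are symmetric matrices. Subtracting these moments, we obtain
\begin{equation}\label{form}
\la L\psi,F\ra=\mc T(F,F')+\mc B(F,F').
\end{equation}
Here $\mc B$ is a finite linear combination of terms $\la\partial F,\partial'F'\ra$, and
\[
\mc T(F,F')=\tfrac12\sum_{\alpha,\beta\le m}M^i_{\alpha\beta}\big\la c_{(0,\alpha)}F,\,(c_{(e_i,\beta)}-c_{(-e_i,\beta)})F'\big\ra.
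\]
The form $\mc T$ is antisymmetric. It follows that $\mc B(F',F')=-\mc E(F')$. By continuity, this identity extends to all series that are limits of such $F'$ in the seminorms $\|\partial\,\cdot\,\|$.

\subsection*{Step 4: removing the transport}
The form $\mc T$ preserves the degree, and it vanishes in degree one. In degree $k\ge2$ it acts on kernels on $(\bb Z^d)^k/\bb Z^d$ as a Fourier multiplier. Its symbol is anti-Hermitian and bounded by $C_k|p|$. Since $\Psi_k$ has finite energy, $\mc T(\Psi,\cdot)$ is continuous on $\ell^2$ in each degree.

Let $F^\eps$ be obtained from $\Psi_k$ by removing the frequencies $|p|\le\eps$. Then $F^\eps\in\ell^2$ and $\mc T(\Psi,F^\eps)=0$. As $\eps\to0$, $F^\eps\to\Psi_k$ in energy. The components carrying a non-conserved label, which are in $\ell^2$ by \eqref{hardy}, also converge in $\ell^2$. By Hardy's inequality, the restriction of $F^\eps$ to the diagonals tends to zero in $\ell^2$.

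Set $F^\eps$ equal to zero on the diagonals, and truncate it to a large finite support. In this way we obtain series $F'=\bar\psi$, with $\psi$ local, such that $\mc T(\Psi,F')\to0$ and $\|\partial(F'-\Psi_k)\|\to0$ for every difference $\partial$. By \eqref{harm} and \eqref{form},
\begin{equation}\label{B0}
\mc B(\Psi,\Psi_k)=0\qquad\text{for every }k.
\end{equation}

\subsection*{Step 5: cutoff in the degree}
Let $\vartheta(k)$ be equal to $1$ for $k\le N$, equal to $0$ for $k\ge2N$, and linear in between. Put $\Psi^N=\sum_k\vartheta(k)\Psi_k$. By \eqref{B0},
\[
\mc E(\Psi^N)=-\mc B(\Psi^N,\Psi^N)=\sum_{k,k'}\vartheta(k')\big(\vartheta(k')-\vartheta(k)\big)\mc B(\Psi_k,\Psi_{k'}).
\]
Only the terms with $|k-k'|\le|Q|$ and $N-|Q|\le k\le2N+|Q|$ contribute. By \eqref{hardy},
\[
\mc E(\Psi^N)\le\frac CN\sum_{N-C\le k\le2N+C}k\,\mathsf e_k\xrightarrow[N\to\infty]{}0.
\]
On the other hand, $\|\Psi^N-\Pi_0\Psi^N\|^2\le C\mc E(\Psi^N)$, and $\Psi^N-\Pi_0\Psi^N$ agrees with $Z$ in all degrees below $N-|Q|$. Hence $Z=0$, and Lemma \ref{liou} is proved. \qed

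\end{document}
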